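\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\title{Sarkisov links for polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\cg}{\operatorname{cov.gon}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textbf{Step #1}}\\}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
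\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\begin{abstract}
For a polynomial automorphism of $\A^n$ with $n\geq 3$, regarded as a Cremona
transformation, we construct a decomposition into Sarkisov links with restricted
centers. If $n=3$, then the links contract and extract only rational surfaces; for
any $n$, their centers of codimension two have geometric genus zero and bounded
covering gonality. It follows that $\Aut(\A^n)$ lies in the kernel of the
homomorphisms of Blanc, Lamy and Zimmermann, as these authors expected. More
generally, for any Cremona transformation, we bound the covering gonality of the
centers of codimension two in terms of the divisors which it extracts.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

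\part{Preliminaries}\label{part:prelim}

\section{Introduction}\label{section:intro}

The ground field is $\C$, and $n$ denotes an integer with $n\geq 3$. The
\emph{Cremona group} $\Bir(\pr^n)$ is the group of birational self-maps of $\pr^n$.
It contains the group $\Aut(\A^n)$ of \emph{polynomial automorphisms}. By Corti
\cite{Cor95} for $n=3$ and by Hacon and McKernan \cite{HM13} in general, every
element of $\Bir(\pr^n)$ is a composition of \emph{Sarkisov links} between Mori
fiber spaces. A link involves at most two divisorial contractions. We call their
exceptional divisors the \emph{exceptional divisors of the link}, and the images of
these divisors the \emph{centers of the link} (see Definition
\ref{definition:link}). The \emph{covering gonality} $\cg(S)$ of a positive
dimensional variety $S$ is the least integer $c$ such that a general point of $S$
lies on an irreducible curve of gonality at most $c$.

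Blanc, Lamy and Zimmermann \cite{BLZ21} used Sarkisov links to show that
$\Bir(\pr^n)$ is not simple. Let $d$ be their bound for the pluri-anticanonical
degrees of terminal weak Fano $n$-folds (see Definition \ref{definition:d}), and set
\[
c_n:=\max\{d,8\}.
\]
In \cite[Theorem D]{BLZ21}, they constructed a homomorphism from the groupoid of
birational maps between rational Mori fiber spaces of dimension $n$ to a free
product of direct sums of $\Z/2$. It sends a link of type II between conic bundles
to a generator if its centers, which have codimension two, have covering gonality
bigger than $c_n$. It sends all other links, and all isomorphisms of Mori fiber
spaces, to the identity. We denote its restriction to $\Bir(\pr^n)$ by $\Phi$. All
the quotients of $\Bir(\pr^n)$ in \cite{BLZ21} are obtained from $\Phi$. In
particular, so is the homomorphism onto $\Z/2$ in \cite[Theorem C]{BLZ21}, which
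shows that linear and Jonqui\`eres maps do not generate $\Bir(\pr^n)$.

The last result is an analogue of the theorem of Shestakov and Umirbaev \cite{SU04}
that $\Aut(\A^3)$ is not generated by affine and elementary automorphisms. Thus one
may ask whether $\Phi$ can detect a polynomial automorphism. Two expectations are
stated and left open in \cite[\S 1.C]{BLZ21}:
\begin{itemize}
\item[(A)]
The whole group $\Aut(\A^n)$ lies in the kernel of the homomorphism of
\cite[Theorem C]{BLZ21}.
\item[(B)]
Every element of $\Aut(\A^n)$ has a decomposition into Sarkisov links which contract
only rational varieties, or more generally only varieties birational to
$\pr^2\times B$ with $\dim B=n-3$.
\end{itemize}
As observed there, (B) would give the inclusion $\Aut(\A^n)\subset\Ker\Phi$, and
hence (A).

The closest earlier result is due to Frumkin \cite{Fru73}, with a short proof by
Lamy \cite[Corollary 6]{Lam14}: an automorphism of $\A^3$ can be resolved by blowing
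up points and smooth rational curves. Blanc, Cheltsov, Duncan and Prokhorov
\cite{BCDP22} later bounded the divisors contracted by a birational map by bounding
those contracted by links. For (A) and (B) we need to go in the opposite direction.
The difficulty is that a divisor which the map does not contract can be contracted
by one link and extracted again by a later one. If the two links belong to different
conic bundles, then their images do not cancel in the free product.

In this article, we prove (A) for all $n$, and (B) for $n=3$. Our main result is the
following:

\begin{thm}\label{thm:main}
Any $f\in\Aut(\A^n)\subset\Bir(\pr^n)$ has a decomposition into Sarkisov links with
the following properties:
\begin{enumerate}
\item\label{thm:main1}
Every center $S$ of codimension two satisfies $\cg(S)\leq c_n$, and a smooth
projective model of $S$ has geometric genus zero.
\item\label{thm:main2}
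If $n=3$, then every exceptional divisor of every link is a rational surface.
\end{enumerate}
In particular, we have $\Aut(\A^n)\subset\Ker\Phi$ for every $n\geq 3$.
\end{thm}

We remark that (B) remains open for $n\geq 4$. For example, our argument does not
exclude a non-uniruled center of codimension two with geometric genus zero and small
covering gonality.

The bound in Theorem \ref{thm:main} \eqref{thm:main1} is a special case of a general
statement. For a birational map $g$ between smooth projective varieties, let
$\gamma(g)$ be the maximum of $\cg(S)$ over the prime divisors, birational to
$\pr^1\times S$, which $g$ contracts. This invariant was considered in
\cite{BCDP22}. See Definition \ref{definition:ruled} for singular varieties.

\begin{thm}\label{thm:general}
Let $f\colon X\dashrightarrow X'$ be a birational map between $n$-dimensional Mori
fiber spaces. Assume that $X$ is smooth and rationally connected. Then $f$ has a
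decomposition into Sarkisov links such that every center $S$ of codimension two
satisfies
\[
\cg(S)\leq\max\left\{c_n,\,\gamma(f^{-1})\right\}.
\]
\end{thm}

As a consequence, all polynomial automorphisms can be added to the generators in
\cite[Theorem C]{BLZ21}:

\begin{corollary}\label{corollary:generators}
Let $\Bbbk$ be a subfield of $\C$, and let $\Sigma\subset\Bir_\Bbbk(\pr^n)$ be a
subset whose cardinality is smaller than that of $\Bbbk$. Then there is a surjective
homomorphism $\Bir_\Bbbk(\pr^n)\to\Z/2$ whose kernel contains $\PGL_{n+1}(\Bbbk)$,
all Jonqui\`eres maps, $\Aut_\Bbbk(\A^n)$ and $\Sigma$.
\end{corollary}

Let us explain the proof. We fix one resolution $W$ of $f$, and we obtain all
varieties in the links from minimal model programs of $W$. On $W$, we consider
\emph{$(-1)$-divisors}, i.e., divisors which are ruled over a non-uniruled variety
and have degree $-1$ on their rulings (see Definition \ref{definition:minus-one}).
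We show that such a divisor can be contracted only along its rulings, and that the
earlier steps of the program never touch a general ruling. It follows that, if a
link extracts a $(-1)$-divisor with a base of large covering gonality, then it
contracts another one. Hence, if such a divisor is contracted on one of the Mori
fiber spaces in the decomposition, then such a divisor is contracted on all of them.
The choice of $W$ excludes this for $X$.

The article has three parts. In Part \ref{part:prelim}, we collect facts on the
minimal model program (\S \ref{section:basics}) and we choose the resolution $W$
(\S \ref{section:ruled}). Part \ref{part:construction} contains the main argument.
We study contractions of $(-1)$-divisors in \S \ref{section:contraction}, and we
prove Theorem \ref{thm:general} in \S \ref{section:links}. In Part
\ref{part:application}, we add restrictions which come from Hodge theory
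(\S \ref{section:hodge}), and we prove Theorem \ref{thm:main} and Corollary
\ref{corollary:generators} (\S \ref{section:kernel}).

\section{On minimal model programs and Sarkisov links}\label{section:basics}

We use the language of \cite{KM98}. For a birational map $\varphi$, the complement
of the largest open set on which $\varphi$ is an open immersion is denoted by
$\Exc(\varphi)$.

\begin{definition}\label{definition:mmp}
\begin{enumerate}
\item
A \emph{terminal variety} is a normal projective $\Q$-factorial variety with
terminal singularities. Such a variety is smooth in codimension two.
\item
A \emph{divisorial contraction} is an elementary divisorial contraction between
terminal varieties. It is automatically $K$-negative. An \emph{MMP map} is a
composition of divisorial contractions and $K$-flips of terminal varieties.
\item
A \emph{Mori fiber space} $X/B$ is a $K_X$-negative elementary contraction $X\to B$
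of a terminal variety with $\dim B<\dim X$. It is a \emph{conic bundle} if
$\dim B=\dim X-1$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lemma:rational-curves}
\begin{enumerate}
\item\label{rc1}
Let $(Z,\Delta)$ be a projective klt pair, and let $Z\to\bar{Z}$ be a birational
contraction morphism such that $-(K_Z+\Delta)$ is relatively ample. Then each
irreducible component of the exceptional locus is covered by contracted rational
curves.
\item\label{rc2}
For a $K$-flip $Z\dashrightarrow Z^+$ of a terminal variety, each irreducible
component of the flipped locus is uniruled.
\item\label{rc3}
Let $\tilde{Z}\to Z$ be a projective resolution of a terminal variety. Then each
exceptional prime divisor is covered by contracted rational curves.
\item\label{rc4}
Let $\pi\colon Y\to X$ be a divisorial contraction whose center $S$ has codimension
two. Then $\pi$ is the blowup along $S$ over a neighborhood of the generic point of
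$S$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{rc1} is \cite[Theorem 1]{Kaw91}.

\eqref{rc2}
Take a general ample $\Q$-divisor $D$ such that $K_Z+D$ is trivial on the flipping
ray. Then $(Z^+,D^+)$ is klt. Apply \eqref{rc1} to $(Z^+,(1+\varepsilon)D^+)$ for
$0<\varepsilon\ll 1$.

\eqref{rc3}
By \cite{BCHM10}, a $K_{\tilde{Z}}$-MMP with scaling over $Z$ terminates. It ends
with $Z$, since $Z$ is terminal and $\Q$-factorial. Apply \eqref{rc1} to the step
which contracts the divisor.

\eqref{rc4}
Over $\sO_{X,S}$, the morphism $\pi$ is a proper birational morphism of regular
two-dimensional schemes with only one exceptional curve. Hence it is the blowup of
the closed point.
\end{proof}

The next two lemmas are standard consequences of \cite{BCHM10}. We include the short
proofs.

\begin{lemma}\label{lemma:discrepancy}
Let $V$ be a normal projective variety, and let $\Delta$ be an effective
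$\Q$-divisor such that $K_V+\Delta$ is $\Q$-Cartier. If an exceptional prime divisor
$S$ over $V$ is not uniruled, then its discrepancy satisfies
$a(S,V,\Delta)\leq -1$.
\end{lemma}

\begin{proof}
Take a resolution $V'\to V$ on which $S$ is a smooth divisor, and a rational number
$0<t<1$. By \cite{BCHM10}, a $(K_{V'}+tS)$-MMP with scaling over $V$ ends with a
minimal model $\mu\colon V''\to V$. It does not contract $S$ by Lemma
\ref{lemma:rational-curves} \eqref{rc1}. The $\Q$-divisor
\[
N:=K_{V''}+tS-\mu^*(K_V+\Delta)
\]
is $\mu$-nef and satisfies $\mu_*N=-\Delta$. The negativity lemma
\cite[Lemma 3.39]{KM98} gives $N\leq 0$. Thus $a(S,V,\Delta)+t\leq 0$ for all such
$t$.
\end{proof}

\begin{lemma}\label{lemma:psef}
Let $r\colon V\to\Gamma$ be a surjective morphism of smooth projective varieties
with general fiber $\ell\cong\pr^1$. Assume that $\Gamma$ is not uniruled. Let
$\Theta$ be an effective $\Q$-divisor with $(\Theta\cdot\ell)=2$ whose horizontal
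components have coefficients less than $1$. Then $K_V+\Theta$ is pseudo-effective.
\end{lemma}

\begin{proof}
We may drop the vertical components of $\Theta$. Take a log resolution which is an
isomorphism over a dense open subset of $\Gamma$, and replace $\Theta$ with its
strict transform. Then we may assume that $(V,\Theta)$ is klt.

Assume that $K_V+\Theta$ is not pseudo-effective. By
\cite[Corollary 1.3.3]{BCHM10}, there is a birational contraction
$\psi\colon V\dashrightarrow V_1$ with $(V_1,\psi_*\Theta)$ klt, together with a
$(K_{V_1}+\psi_*\Theta)$-negative fibration. A very general fiber $F$ of this
fibration is rationally connected by \cite{Zha06}. Since $\Gamma$ is not uniruled,
the only rational curve through a very general point of $V$ is the fiber of $r$.
Hence $F$ is the strict transform of a fiber $\ell$. In particular, $F$ is a curve,
so it avoids the closed set $\Exc(\psi^{-1})$ of codimension at least two. We get
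\[
0=\left((K_V+\Theta)\cdot\ell\right)=\left((K_{V_1}+\psi_*\Theta)\cdot F\right)<0,
\]
a contradiction.
\end{proof}

\begin{definition}\label{definition:link}
\begin{enumerate}
\item
A \emph{Sarkisov link} $\chi\colon X/B\dashrightarrow X^+/B^+$ with \emph{base} $T$
is given by a commutative diagram
\begin{equation}\label{equation:link}
\xymatrix{
Y \ar@{-->}[rr] \ar[d]_-{\pi} && Y^+ \ar[d]^-{\pi^+} \\
X \ar@{-->}[rr]^-{\chi} \ar[d]_-{\eta} && X^+ \ar[d]^-{\eta^+} \\
B \ar[r] & T & B^+ \ar[l]
}
\end{equation}
whose two sides are the two ends of the two-ray game of $Y$ over $T$. The map
$Y\dashrightarrow Y^+$ is a possibly empty sequence of log flips over $T$ between
terminal varieties, which form the \emph{top row}. Either $\pi$ is a divisorial
contraction and $B=T$, or $\pi$ is the identity and $B\to T$ is an elementary
contraction. The same holds on the right. The link is of type I if only $\pi$ is
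divisorial, of type II if both $\pi$ and $\pi^+$ are, of type III if only $\pi^+$
is, and of type IV otherwise.
\item
Let $W$ be a smooth projective variety with a given birational map to $X$. We say
that $\chi$ is \emph{controlled by $W$} if there is an ample $\Q$-divisor $A$ on $W$
with the following property. If $Z$ is $X$, $X^+$ or a variety in the top row, then
the induced map $\varphi\colon W\dashrightarrow Z$ is an MMP map, and
$K_Z+\varphi_*A$ is $\Q$-linearly equivalent to a pullback from $T$.
\end{enumerate}
\end{definition}

If $\chi$ is controlled by $W$, then so is $\chi^{-1}$. We also recall that the top
row of a link contains a variety whose anti-canonical divisor is nef and big over
$T$ (see \cite[Remark 3.10]{BLZ21} or \cite[\S 3]{BCDP22}). As usual, a
decomposition into links may contain isomorphisms of Mori fiber spaces, and we omit
them from the notation.

We need the Sarkisov program in the form in which it is proved in \cite{HM13}.

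\begin{thm}[{\cite{HM13}}]\label{thm:HM}
Let $X/B$ and $X'/B'$ be Mori fiber spaces, and let $W$ be a smooth projective
variety with birational morphisms $W\to X$ and $W\to X'$. Then the induced map
$X\dashrightarrow X'$ is a composition
\[
X=X_0\stackrel{\chi_1}{\dashrightarrow}X_1\stackrel{\chi_2}{\dashrightarrow}\cdots
\stackrel{\chi_s}{\dashrightarrow}X_s=X'
\]
of Sarkisov links controlled by $W$.
\end{thm}

\begin{proof}
Both $X/B$ and $X'/B'$ are outcomes of the $K_W$-MMP. We apply the proof of
\cite[Theorem 1.3]{HM13} to the pair $(W,0)$. This pair is log smooth and its maps
to $X$ and $X'$ are morphisms, so it is not replaced in the proof of
\cite[Lemma 4.1]{HM13}. That lemma gives a polygon of ample $\R$-divisors $\Theta$
on $W$, which is divided into rational polygons according to the ample model of
$K_W+\Theta$. Each link comes from a vertex $\Theta$ by \cite[Theorem 3.7]{HM13}.
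Its base is the ample model of $K_W+\Theta$, and the varieties $Z$ in Definition
\ref{definition:link} are the ample models of the two-dimensional polygons which
contain $\Theta$. The maps $W\dashrightarrow Z$ are MMP maps by
\cite[Lemma 3.6]{HM13}. Thus we can take $A:=\Theta$.
\end{proof}

Finally, we fix the constant $d$. Its existence follows from Birkar's boundedness
theorem \cite{Bir21}.

\begin{definition}[{\cite[\S 1.E and \S 5]{BLZ21}}]\label{definition:d}
We fix positive integers $m$ and $d$ with the following property. For every
$n$-dimensional projective variety $F$ with terminal singularities and with $-K_F$
nef and big, the divisor $-mK_F$ is Cartier and base point free, and
$(-mK_F)^{n}\leq d$.
\end{definition}

This is the only property of the constant in \cite[Theorem D]{BLZ21} that we use. By
considering $F\times\pr^{n-k}$, we see that the same $m$ and $d$ work in every
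dimension $k\leq n$.

\section{Uniquely ruled divisors and resolutions}\label{section:ruled}

The covering gonality is a birational invariant, and $\cg(S)=1$ holds if and only if
$S$ is uniruled. If $S'\dashrightarrow S$ is dominant and generically finite of
degree $e$, then we have
\begin{equation}\label{equation:cover}
\cg(S)\leq\cg(S')\leq e\cdot\cg(S),
\end{equation}
by taking images and preimages of curves (cf.\ \cite[\S 1]{BDELU17}).

\begin{definition}\label{definition:ruled}
\begin{enumerate}
\item
Let $E$ be a uniruled variety of dimension $n-1$, and let $E\dashrightarrow\Gamma$
be the maximal rationally connected fibration of a smooth model of $E$, with
$\Gamma$ smooth and projective. By \cite{GHS03}, $\Gamma$ is not uniruled. If
$\dim\Gamma=n-2$, then we say that $E$ is \emph{uniquely ruled} with \emph{base}
$\Gamma$, we call the general fibers the \emph{rulings}, and we set
$\gamma(E):=\cg(\Gamma)$. Otherwise, we set $\gamma(E):=1$.
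\item
For a birational map $g$ between terminal $n$-folds, let $\gamma(g)$ be the maximum
of $\gamma(E)$ over the prime divisors $E$ contracted by $g$. These divisors are
uniruled by Lemma \ref{lemma:rational-curves} \eqref{rc3}. If there is no such
divisor, then we set $\gamma(g):=1$.
\end{enumerate}
\end{definition}

If $E$ is birational to $\pr^1\times S$, then $\gamma(E)=\cg(S)$. If $E$ is uniquely
ruled, then the only rational curve through a very general point of $E$ is the
ruling.

The next lemma and proposition extend results of Frumkin and Lamy on smooth
threefolds. The proof follows the idea of \cite[Lemma 5]{Lam14}.

\begin{lemma}\label{lemma:indeterminacy}
Let $g\colon Z\dashrightarrow Z'$ be a birational map between terminal $n$-folds,
and let $S\subset Z$ be a non-uniruled subvariety of codimension two which lies in
the indeterminacy locus of $g$. Then $g^{-1}$ contracts a prime divisor $D$ with
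$\gamma(D)\geq\cg(S)$.
\end{lemma}

\begin{proof}
The local ring $\sO_{Z,S}$ is regular of dimension two. Over its spectrum, we
resolve the linear system which defines $g$ by successively blowing up base points.
At least one blowup is needed. The last exceptional curve is a projective line over
a finite extension $\C(S')$ of $\C(S)$, and the resolved linear system has positive
degree on it. Hence we get an exceptional prime divisor $D$ over $Z$, birational to
$\pr^1\times S'$, whose rulings are not contracted by the map to $Z'$. Since $S'$ is
not uniruled, $D$ has no other covering family of rational curves. By Lemma
\ref{lemma:rational-curves} \eqref{rc3}, $D$ is not exceptional over $Z'$. We have
$\gamma(D)=\cg(S')\geq\cg(S)$ by \eqref{equation:cover}.
\end{proof}

\begin{proposition}\label{proposition:resolution}
Let $f\colon X\dashrightarrow X'$ be a birational map between terminal $n$-folds
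with $X$ smooth. Then there is a sequence $W\to X$ of blowups along smooth
irreducible subvarieties such that $W\to X'$ is a morphism and the following hold:
\begin{enumerate}
\item\label{res1}
Every blown-up subvariety $S$ of codimension two satisfies
$\cg(S)\leq\gamma(f^{-1})$.
\item\label{res2}
Every exceptional prime divisor $E$ of $W\to X$ satisfies
$\gamma(E)\leq\gamma(f^{-1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite[Main Theorem II]{Hir64}, we can resolve $f$ by blowups $W_{j+1}\to W_j$
along smooth irreducible subvarieties $S_j$ which lie in the indeterminacy loci of
$W_j\dashrightarrow X'$. Assume that $S_j$ has codimension two. If $S_j$ is
uniruled, then $\cg(S_j)=1$. Otherwise, Lemma \ref{lemma:indeterminacy} gives a
prime divisor $D\subset X'$ with $\gamma(D)\geq\cg(S_j)$ which is exceptional over
$W_j$, and hence over $X$. This shows \eqref{res1}. The exceptional divisor over
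$S_j$ has $\gamma=\cg(S_j)$ if $S_j$ has codimension two, and $\gamma=1$ otherwise.
Thus \eqref{res2} follows.
\end{proof}

\begin{definition}\label{definition:minus-one}
Let $Z$ be a terminal $n$-fold, and let $E\subset Z$ be a uniquely ruled prime
divisor with base $\Gamma$. We say that $E$ is a \emph{$(-1)$-divisor} if there are
dense open subsets $E^\circ\subset E\setminus\Sing Z$ and
$\Gamma^\circ\subset\Gamma$ such that $E^\circ\to\Gamma^\circ$ is a smooth proper
morphism whose fibers $\ell\cong\pr^1$ satisfy $(E\cdot\ell)=-1$.
\end{definition}

By adjunction, we also have $(K_Z\cdot\ell)=-1$. We shrink $\Gamma^\circ$ freely.

\begin{example}\label{example:minus-one}
If the center $S$ of a divisorial contraction has codimension two and is not
uniruled, then the exceptional divisor is a $(-1)$-divisor whose base is birational
to $S$. This follows from Lemma \ref{lemma:rational-curves} \eqref{rc4}.
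\end{example}

\begin{lemma}\label{lemma:lift}
Let $E$ be a $(-1)$-divisor with base $\Gamma$ on a terminal $n$-fold $Z$.
\begin{enumerate}
\item\label{lift1}
If a closed subset of $Z$ of codimension at least two meets a general ruling, then
it has an irreducible component $S\subset E$ of dimension $n-2$ which dominates
$\Gamma$. In particular, $S$ is not uniruled.
\item\label{lift2}
Let $\varphi\colon W\dashrightarrow Z$ be an MMP map. Then there is a $(-1)$-divisor
on $W$ whose base dominates $\Gamma$, and which is either the strict transform of
$E$ or contracted by $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{lift1} is clear from $\dim\Gamma=n-2$.

\eqref{lift2}
By induction, we may assume that $\varphi$ is a flip or a divisorial contraction. If
$\Exc(\varphi^{-1})$ is disjoint from a general ruling, then we take the strict
transform of $E$. Otherwise, by \eqref{lift1} and Lemma \ref{lemma:rational-curves}
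\eqref{rc2}, $\varphi$ is a divisorial contraction whose center has codimension two
and dominates $\Gamma$. By Example \ref{example:minus-one}, we can take its
exceptional divisor.
\end{proof}

\part{Construction of decompositions}\label{part:construction}

\section{Contractions of $(-1)$-divisors}\label{section:contraction}

Throughout \S \ref{section:contraction}, let $W$ be a smooth projective $n$-fold,
let $E\subset W$ be a $(-1)$-divisor with base $\Gamma$ and general ruling $\ell$,
and let $\varphi\colon W\dashrightarrow Y$ be an MMP map which does not contract
$E$. We set $E_Y:=\varphi_*E$.

The map $\varphi^{-1}$ contracts no divisor. By Lemmas \ref{lemma:indeterminacy} and
\ref{lemma:lift} \eqref{lift1}, the indeterminacy locus of $\varphi$ is disjoint
from $\ell$. Thus, after shrinking $\Gamma^\circ$, we can take a resolution
\[\xymatrix{
& \hat{W} \ar[dl]_-{p} \ar[dr]^-{q} & \\
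W \ar@{-->}[rr]^-{\varphi} && Y
}\]
such that $p$ is an isomorphism over a neighborhood of $E^\circ$, the strict
transform $\hat{E}$ of $E$ is smooth, and $E^\circ\to\Gamma^\circ$ extends to a
morphism $r\colon\hat{E}\to\Gamma$. We also regard $\ell$ as a curve on $\hat{W}$.
Since $Y$ is $\Q$-factorial, $\Exc(q)$ is a union of prime divisors $F_k$. We write
\[
K_{\hat{W}}=q^*K_Y+\sum_k a_kF_k,\qquad q^*E_Y=\hat{E}+\sum_k v_kF_k,
\]
where $a_k>0$ and $v_k\geq 0$. Let $\bar{E}$ be the normalization of $E_Y$, and let
$\beta\colon\hat{E}\to\bar{E}$ be the induced morphism. We have
$(K_Y+E_Y)|_{\bar{E}}=K_{\bar{E}}+\Delta$, where the different $\Delta$ is
effective, and
\begin{equation}\label{equation:adjunction}
K_{\hat{E}}=\beta^*(K_{\bar{E}}+\Delta)+\sum_k(a_k-v_k)F_k|_{\hat{E}}
\end{equation}
(see \cite[\S 4.1]{Kol13}).

\begin{proposition}\label{proposition:untouched}
Assume that $E_Y$ is the exceptional divisor of a divisorial contraction
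$\pi\colon Y\to X$. Then $\pi$ contracts the rulings, and $\varphi$ is an
isomorphism on a neighborhood of $\ell$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemma:rational-curves} \eqref{rc1}, $E_Y$ is covered by rational
curves contracted by $\pi$. Hence $\pi$ contracts the rulings. Since $-E_Y$ is
$\pi$-ample, we have $(q^*E_Y\cdot\ell)<0$, that is,
\[
\sum_k v_k(F_k\cdot\ell)<1.
\]
It is enough to show that $\ell$ is disjoint from every $F_k$. Assume that $\ell$
meets $F_1$. Then $F_1\cap\hat{E}$ has an irreducible component $S$ which dominates
$\Gamma$, and $S$ is not uniruled. Let $\mu_k$ be the multiplicity of $S$ in
$F_k|_{\hat{E}}$. We have $\mu_1\geq 1$ and $0\leq\mu_k\leq(F_k\cdot\ell)$, so
\begin{equation}\label{equation:small}
\sum_k v_k\mu_k<1.
\end{equation}

Assume that $\dim q(S)=n-2$. Then $q(F_1)=q(S)$, and $Y$ is smooth at the generic
point of $q(S)$. The divisor $E_Y$ passes through this point and is Cartier there.
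Hence $v_1\geq 1$, which contradicts \eqref{equation:small}.

Assume that $\dim q(S)<n-2$. Then $S$ is an exceptional divisor over $\bar{E}$. By
\eqref{equation:adjunction} and \eqref{equation:small}, we have
\[
a(S,\bar{E},\Delta)=\sum_k(a_k-v_k)\mu_k>-1.
\]
This contradicts Lemma \ref{lemma:discrepancy}.
\end{proof}

We will apply the next proposition twice: to a divisorial contraction, and to the
morphism onto the base of a link.

\begin{proposition}\label{proposition:fibers}
Assume that $\varphi$ is an isomorphism on a neighborhood of $\ell$. Let
$\rho\colon Y\to T$ be a morphism to a projective variety which contracts $\ell$.
Assume that there are an ample $\Q$-divisor $A$ on $W$ and an effective
$\Q$-divisor $G$ on $Y$ such that $E_Y\not\subset\Supp G$, $(G\cdot\ell)\leq 1$ and
\[
K_Y+E_Y+\varphi_*A+G\sim_\Q\rho^*L
\]
for a $\Q$-Cartier $\Q$-divisor $L$ on $T$. Then we have $\dim\rho(E_Y)=n-2$.
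\end{proposition}

\begin{proof}
The proof has two steps.

\step{1}
Fix a very ample divisor $H$ on $\Gamma$. We show that
\[
N:=K_{\hat{E}}+(p^*A+q^*G)|_{\hat{E}}-\varepsilon r^*H
\]
is pseudo-effective for some $\varepsilon>0$, after a small change of $A$ and $G$.

For a rational number $0<\delta\ll 1$, we replace $A$ and $G$ with
$A+\delta\varphi^{-1}_*G$ and $(1-\delta)G$. Then the assumptions still hold, and
$(G\cdot\ell)<1$. Hence the horizontal components of $q^*G|_{\hat{E}}$ have
coefficients less than $1$. The $\Q$-divisor $p^*A|_{\hat{E}}$ is semiample and big.
Thus we can write
\[
p^*A|_{\hat{E}}\sim_\Q\varepsilon_0r^*H+D
\]
with $\varepsilon_0>0$ and $D\geq 0$. We can also take an effective
$M\sim_\Q p^*A|_{\hat{E}}$ with coefficients less than $1$ which has no common
component with $D+q^*G|_{\hat{E}}$. For a rational number $0<t\ll 1$, the horizontal
components of
\[
\Theta:=q^*G|_{\hat{E}}+tD+(1-t)M
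\]
have coefficients less than $1$. Moreover, we have
$(\Theta\cdot\ell)=-\left((K_Y+E_Y)\cdot\ell\right)=2$. By Lemma \ref{lemma:psef},
$K_{\hat{E}}+\Theta$ is pseudo-effective. It is $\Q$-linearly equivalent to $N$ with
$\varepsilon=t\varepsilon_0$.

\step{2}
Let $F$ be an irreducible component of a general fiber of $\bar{E}\to\rho(E_Y)$. We
know that $\dim F\geq 1$. Assume that $\dim F\geq 2$. Let $C\subset F$ be a curve
cut out by general very ample divisors of $\bar{E}$. It avoids the singular locus of
$\bar{E}$ and the set $\beta(\Exc(\beta))$, since both have codimension at least
two. Thus we can regard $C$ as a curve on $\hat{E}$. Such curves move in a family
which covers a dense subset of $\hat{E}$, so $(N\cdot C)\geq 0$. Since the general
fibers of $r$ are curves, $r$ is not constant on $F$. Hence $(r^*H\cdot C)>0$.

Since $\Delta$ is effective, we have
$(K_{\hat{E}}\cdot C)\leq\left(q^*(K_Y+E_Y)\cdot C\right)$. By the negativity lemma,
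$q^*\varphi_*A-p^*A$ is effective and $q$-exceptional, so
$(p^*A\cdot C)\leq(q^*\varphi_*A\cdot C)$. Since $\rho\circ q$ contracts $C$, we get
\[
0\leq(N\cdot C)\leq(q^*\rho^*L\cdot C)-\varepsilon(r^*H\cdot C)<0,
\]
a contradiction. Thus $\dim F=1$, and the assertion follows.
\end{proof}

\begin{corollary}\label{corollary:center}
Assume that $E_Y$ is the exceptional divisor of a divisorial contraction
$\pi\colon Y\to X$. Then $\pi(E_Y)$ has codimension two and is birational to
$\Gamma$.
\end{corollary}

\begin{proof}
By Proposition \ref{proposition:untouched}, $\varphi$ is an isomorphism on a
neighborhood of $\ell$, and $\ell$ spans the ray contracted by $\pi$. Take an ample
$\Q$-divisor $A$ on $W$ with $(A\cdot\ell)=2$. Then $K_Y+E_Y+\varphi_*A$ is trivial
on $\ell$, so it is a pullback from $X$. Proposition \ref{proposition:fibers} with
$\rho=\pi$ and $G=0$ gives $\dim\pi(E_Y)=n-2$. By Lemma \ref{lemma:rational-curves}
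\eqref{rc4}, a general fiber of $E_Y\to\pi(E_Y)$ is a single ruling.
\end{proof}

\section{Links which extract $(-1)$-divisors}\label{section:links}

In this section, we prove Theorem \ref{thm:general}. We use the notation in
\eqref{equation:link}. The first lemma treats centers which dominate the base. Its
argument is the one used in \cite[\S 5]{BLZ21} for elementary relations.

\begin{lemma}\label{lemma:horizontal}
Let $\chi$ be a link of type I or II between rationally connected $n$-folds. If the
center $S$ of $\pi$ has codimension two and dominates $B$, then $\cg(S)\leq c_n$.
\end{lemma}

\begin{proof}
Take a variety $Y^*$ in the top row such that $-K_{Y^*}$ is nef and big over $T=B$.
Let $F$, $F_Y$ and $F^*$ be the fibers of $X$, $Y$ and $Y^*$ over a general point of
$B$. They have terminal singularities and dimension $k:=n-\dim B\geq 2$. The divisor
$-K_F$ is ample, $-K_{F^*}$ is nef and big, and $F_Y\dashrightarrow F^*$ is an
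isomorphism in codimension one.

Assume that $k=2$, and let $e$ be the degree of $S\to B$. Then $F^*\cong F_Y$ is the
blowup of the del Pezzo surface $F$ at $e$ points. From $0<K_{F^*}^2\leq 9-e$, we
get $e\leq 8$. Since $B$ is rationally connected and $\dim B\geq 1$, we have
$\cg(S)\leq 8$ by \eqref{equation:cover}.

Assume that $k\geq 3$. Let $S_0$ be an irreducible component of $S\cap F$, and set
$H:=-mK_F$. By Definition \ref{definition:d}, the system $|-mK_{F^*}|$ is base point
free, so $|-mK_{F_Y}|$ has no fixed component. The morphism $F_Y\to F$ is the blowup
along $S_0$ near the generic point of $S_0$. Hence the images of two general members
of $|-mK_{F_Y}|$ are members of $|H|$ which contain $S_0$ and have no common
component. It follows that
\[
\left(H^{k-2}\cdot S_0\right)\leq H^k\leq d.
\]
Since $H$ is ample and base point free, there is a finite morphism
$S_0\to\pr^{k-2}$ of degree at most $d$. Thus $\cg(S_0)\leq d$. The varieties $S_0$
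cover a dense open subset of $S$, so $\cg(S)\leq d$.
\end{proof}

The following proposition is the main step.

\begin{proposition}\label{proposition:exchange}
Let $W$ be a rationally connected smooth projective $n$-fold, and let
$\chi\colon X/B\dashrightarrow X^+/B^+$ be a link controlled by $W$. Let
$E\subset W$ be a $(-1)$-divisor with $\gamma(E)>c_n$ which is contracted by
$W\dashrightarrow X$ but not by $W\dashrightarrow X^+$. Then we have the following:
\begin{enumerate}
\item
The link $\chi$ is a link of type II between conic bundles.
\item
The exceptional divisor $E^+\subset Y^+$ of $\pi^+$ is a $(-1)$-divisor with
$\gamma(E^+)\geq\gamma(E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The proof has three steps. Let $\Gamma$ be the base of $E$, and let $A$ be the ample
$\Q$-divisor in Definition \ref{definition:link}.

\step{1}
We show that $X/B$ is a conic bundle. The map $\chi^{-1}$ contracts the strict
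transform of $E$. Hence $\chi$ is of type I or II, we have $T=B$, and the
exceptional divisor of $\pi$ is $E_Y:=\varphi_*E$, where
$\varphi\colon W\dashrightarrow Y$ is the induced MMP map. By Proposition
\ref{proposition:untouched}, $\varphi$ is an isomorphism on a neighborhood of a
general ruling $\ell$. By Corollary \ref{corollary:center}, the center
$S:=\pi(E_Y)$ has codimension two and is birational to $\Gamma$. Set $B_0:=\eta(S)$
and $\rho:=\eta\circ\pi$. Since $\cg(S)>c_n$, we have $B_0\neq B$ by Lemma
\ref{lemma:horizontal}.

Take an effective Cartier divisor $P$ on $B$ which contains $B_0$. We can write
\[
\rho^*P=k(E_Y+G),
\]
where $k$ is a positive integer and $G$ is an effective $\Q$-divisor whose support
does not contain $E_Y$. Then $(G\cdot\ell)=1$, and $K_Y+E_Y+\varphi_*A+G$ is
$\Q$-linearly equivalent to a pullback from $B$. Proposition
\ref{proposition:fibers} gives $\dim B_0=n-2$. Therefore $\dim B=n-1$, and $B_0$ is
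a prime divisor on $B$.

\step{2}
We describe the fiber of $\rho$ over a general point of $B_0$. Let $C\subset B$ be
the intersection of $n-2$ general very ample divisors, and take $b\in C\cap B_0$.
Since $Y$ is smooth in codimension two, $Y_C:=\rho^{-1}(C)$ is a smooth surface by
Bertini's theorem. A general fiber of $Y_C\to C$ is $\pr^1$.

The set $\Exc(\varphi^{-1})$ has codimension at least two, so it meets $Y_C$ in
finitely many points. Let $R$ be an irreducible component of $\rho^{-1}(b)$. Since
$A$ is ample and $R\not\subset\Exc(\varphi^{-1})$, the class of $\varphi_*A$ has an
effective representative which meets $R$ and does not contain $R$. Thus we have
\[
(-K_{Y_C}\cdot R)=(-K_Y\cdot R)=(\varphi_*A\cdot R)>0.
\]
The fiber over $b$ has anti-canonical degree $2$. It contains $e$ pairwise disjoint
rulings of $E_Y$, where $e$ is the degree of $S\to B_0$, and they are $(-1)$-curves
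on $Y_C$. Since the fiber is connected, we get $e=1$, and the fiber is
$\ell+\ell^+$ for a ruling $\ell$ and an irreducible curve $\ell^+\neq\ell$. In
particular, $B_0$ is birational to $\Gamma$. Since $E_Y$ is disjoint from a general
fiber of $\rho$, we have
\begin{equation}\label{equation:signs}
(E_Y\cdot\ell)=-1,\qquad(E_Y\cdot\ell^+)=1.
\end{equation}
The fiber of $E_Y\to B_0$ over $b$ is $\ell$. Hence, as $b$ varies, the curves
$\ell^+$ sweep out a prime divisor $E'\neq E_Y$ with $\rho(E')=B_0$.

\step{3}
We determine the right side of the link. The exceptional locus of each small
contraction in the top row has dimension at most $n-2$, and it is covered by curves
which map to points of $B$. Thus its image in $B$ has dimension at most $n-3$. It
follows that $Y\dashrightarrow Y^+$ is an isomorphism over a neighborhood of $b$.

Assume that $\chi$ is of type I. Then $Y^+=X^+$. The contraction $B^+\to B$ is
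birational since $\dim B=n-1$, so it is an isomorphism over a neighborhood of $b$.
Hence the elementary contraction $\eta^+$ contracts both $\ell$ and $\ell^+$. This
contradicts \eqref{equation:signs}. Thus $\chi$ is of type II, and $B^+=B$.

By assumption, the strict transform $E_{X^+}$ of $E$ is a divisor on $X^+$. It does
not dominate $B$, so it is numerically trivial over $B$. Therefore it contains the
whole fiber of $\eta^+$ over $b$. This implies that the image of $E'$ in $X^+$ lies
in $E_{X^+}$. Since $E'\neq E_Y$, the strict transform of $E'$ on $Y^+$ is the
exceptional divisor $E^+$. Its center dominates $B_0$. Hence the center has
codimension two, and its covering gonality is at least $\cg(B_0)=\gamma(E)$. We get
the assertion from Example \ref{example:minus-one}.
\end{proof}

Theorem \ref{thm:general} follows from Theorem \ref{thm:HM} and the next result.

\begin{thm}\label{thm:controlled}
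Let $f\colon X\dashrightarrow X'$ be as in Theorem \ref{thm:general}, and let $W$ be
as in Proposition \ref{proposition:resolution}. Set
$\kappa:=\max\{c_n,\gamma(f^{-1})\}$. In any decomposition
\[
X=X_0\stackrel{\chi_1}{\dashrightarrow}X_1\stackrel{\chi_2}{\dashrightarrow}\cdots
\stackrel{\chi_s}{\dashrightarrow}X_s=X'
\]
of $f$ into links controlled by $W$, every center $S$ of codimension two satisfies
$\cg(S)\leq\kappa$.
\end{thm}

\begin{proof}
We prove the following statement by induction on $i$:
\begin{itemize}
\item[$(*_i)$]
Every $(-1)$-divisor $E\subset W$ which is contracted by $W\dashrightarrow X_i$
satisfies $\gamma(E)\leq\kappa$.
\end{itemize}
The statement $(*_0)$ holds by Proposition \ref{proposition:resolution}
\eqref{res2}. Assume $(*_{i-1})$, and assume that $W\dashrightarrow X_i$ contracts a
$(-1)$-divisor $E$ with $\gamma(E)>\kappa$. Then $W\dashrightarrow X_{i-1}$ does not
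contract $E$. We apply Proposition \ref{proposition:exchange} to $\chi_i^{-1}$. We
get an MMP map $W\dashrightarrow Y^+$ and a divisorial contraction
$Y^+\to X_{i-1}$ of a $(-1)$-divisor $E^+$ with $\gamma(E^+)>\kappa$. By Lemma
\ref{lemma:lift} \eqref{lift2}, there is a $(-1)$-divisor on $W$ with
$\gamma>\kappa$ which is contracted by $W\dashrightarrow X_{i-1}$. This contradicts
$(*_{i-1})$. Thus $(*_i)$ holds for all $i$.

Now let $S\subset X_i$ be a center of codimension two. We may assume that $S$ is not
uniruled. By Example \ref{example:minus-one} and Lemma \ref{lemma:lift}
\eqref{lift2}, the map $W\dashrightarrow X_i$ contracts a $(-1)$-divisor $E$ whose
base dominates $S$. Hence $\cg(S)\leq\gamma(E)\leq\kappa$.
\end{proof}

\part{Applications to polynomial automorphisms}\label{part:application}

\section{Restrictions from Hodge theory}\label{section:hodge}

In this section, we see how the middle cohomology of $W$ restricts the links
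controlled by $W$.

\begin{proposition}\label{proposition:pg}
Let $W$ be a smooth projective $n$-fold with $h^{n-1,1}(W)=0$, and let $S$ be a
center of codimension two of a link controlled by $W$. Then a smooth projective
model of $S$ has geometric genus zero.
\end{proposition}

\begin{proof}
Assume the contrary. Then $S$ is not uniruled. By Example \ref{example:minus-one}
and Lemma \ref{lemma:lift} \eqref{lift2}, there is a $(-1)$-divisor $E\subset W$
whose base $\Gamma$ dominates $S$. Take a nonzero class
$\omega\in H^{n-2,0}(\Gamma)$. Let $\hat{E}\to E$ be a resolution which is an
isomorphism over $E^\circ$ and admits a morphism $r\colon\hat{E}\to\Gamma$ extending
$E^\circ\to\Gamma^\circ$. Let $j\colon\hat{E}\to W$ be the induced morphism, and
consider the Gysin image
\[
\xi:=j_*r^*\omega\in H^{n-1,1}(W)=0.
\]
The variety $E^\circ$ is a smooth closed divisor in the open set
$W\setminus(E\setminus E^\circ)$. By the self-intersection formula,
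$\xi|_{E^\circ}$ is the product of $c_1(\sO_W(E))|_{E^\circ}$ and
$r^*\omega|_{E^\circ}$. Integrating along the fibers of $E^\circ\to\Gamma^\circ$, we
get $-\omega|_{\Gamma^\circ}=0$ in $H^{n-2}(\Gamma^\circ,\C)$. On the other hand, a
nonzero holomorphic form on $\Gamma$ has a nonzero class on every dense Zariski open
subset, by \cite[Corollaire 3.2.13]{Del71}. This is a contradiction.
\end{proof}

For threefolds, we can also treat divisors which are contracted to points.

\begin{proposition}\label{proposition:b3}
Let $\varphi\colon W\dashrightarrow X$ be an MMP map from a smooth projective
threefold, let $D\subset W$ be a prime divisor contracted by $\varphi$, and let
$\tilde{D}\to D$ be a resolution. Then the pullback
$H^3(W,\Q)\to H^3(\tilde{D},\Q)$ is surjective. In particular, if $H^3(W,\Q)=0$,
then $D$ is rational.
\end{proposition}

\begin{proof}
We use rational coefficients. Set $\Sigma:=\Exc(\varphi)$ and
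$U:=W\setminus\Sigma$. We can regard $U$ as an open subset of $X$ whose complement
has dimension at most one. Hence $H^4_c(U)\cong H^4(X)$. Since $X$ is a projective
threefold with isolated singularities, the Hodge structure on $H^4(X)$ is pure of
weight $4$ (see \cite[\S 1]{Ste83}). Indeed, $H^4(X)$ agrees with the intersection
cohomology, so it injects into the cohomology of a resolution. On the other hand,
the weights of $H^3(\Sigma)$ are at most $3$. Therefore the second map in the exact
sequence
\[
H^3(W)\to H^3(\Sigma)\to H^4_c(U)
\]
is zero, and the first map is surjective.

Take a dense open subset $D^\circ\subset D$ which is disjoint from the other
components of $\Sigma$ and over which $\tilde{D}\to D$ is an isomorphism. The map
$H^3_c(D^\circ)\to H^3(\tilde{D})$ is surjective, since
$\dim(\tilde{D}\setminus D^\circ)\leq 1$. It factors through $H^3(\Sigma)$. This
gives the first assertion.

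If $H^3(W)=0$, then $b_1(\tilde{D})=b_3(\tilde{D})=0$. The surface $\tilde{D}$ is
uniruled by Lemma \ref{lemma:rational-curves} \eqref{rc1}, so it is rational.
\end{proof}

\section{On the kernel of $\Phi$}\label{section:kernel}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $f\in\Aut(\A^n)$. The only divisor which $f^{-1}$ can contract is the
hyperplane at infinity. Hence $\gamma(f^{-1})=1$. Let $W\to\pr^n$ be as in
Proposition \ref{proposition:resolution}. By Theorem \ref{thm:HM}, we can decompose
$f$ into links controlled by $W$. By Theorem \ref{thm:controlled}, every center of
codimension two has covering gonality at most $c_n$.

The blowup along a smooth subvariety $S$ of codimension at least two adds
$h^{n-2,0}(S)$ to the Hodge number $h^{n-1,1}$. In the sequence $W\to\pr^n$, each
blown-up subvariety either has dimension less than $n-2$ or is uniruled of dimension
$n-2$, by Proposition \ref{proposition:resolution} \eqref{res1}. Thus we have
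$h^{n-1,1}(W)=0$, and Proposition \ref{proposition:pg} completes the proof of
\eqref{thm:main1}.

Assume that $n=3$. Then $W$ is obtained from $\pr^3$ by blowing up points and smooth
rational curves, so $H^3(W,\Q)=0$. Every exceptional divisor of a link is birational
to a divisor contracted by one of the MMP maps $W\dashrightarrow X_i$. Hence
\eqref{thm:main2} follows from Proposition \ref{proposition:b3}.

By \eqref{thm:main1}, the homomorphism of \cite[Theorem D]{BLZ21} sends every link
in the decomposition to the identity. Therefore $f\in\Ker\Phi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:generators}]
By \cite[Theorem C]{BLZ21}, there is a surjective homomorphism
$\Bir_\Bbbk(\pr^n)\to\Z/2$ whose kernel contains $\PGL_{n+1}(\Bbbk)$, all
Jonqui\`eres maps and $\Sigma$. By its construction, it factors through the
restriction of $\Phi$ to $\Bir_\Bbbk(\pr^n)$. Thus its kernel contains
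$\Aut_\Bbbk(\A^n)$ by Theorem \ref{thm:main}.
\end{proof}

The same argument applies to many other Cremona transformations.

\begin{corollary}\label{corollary:kernel}
\begin{enumerate}
\item\label{ker1}
If $f\in\Bir(\pr^n)$ satisfies $\gamma(f)\leq c_n$, then $f\in\Ker\Phi$.
\item\label{ker2}
Let $F\subset\pr^n$ be a hypersurface such that every uniruled irreducible component
$F_0$ of $F$ satisfies $\gamma(F_0)\leq c_n$. Then we have
$\Aut(\pr^n\setminus F)\subset\Ker\Phi$.
\item\label{ker3}
An element $f\in\Bir(\pr^3)$ contracts only rational surfaces if and only if it has
a decomposition into Sarkisov links all of whose exceptional divisors are rational.
\end{enumerate}
\end{corollary}

\begin{proof}
For \eqref{ker1}, apply Theorem \ref{thm:general} to $f^{-1}$. The assertion
\eqref{ker2} follows from \eqref{ker1}, since an automorphism of $\pr^n\setminus F$
can contract only components of $F$.

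Let us consider \eqref{ker3}. A surface contracted by $f$ is birational to an
exceptional divisor of some link in any decomposition. This gives the ``if'' part.
Conversely, assume that $f$ contracts only rational surfaces, so that $\gamma(f)=1$.
The proof of Theorem \ref{thm:main} \eqref{thm:main2} uses only the value of
$\gamma$ for the inverse map. Hence it applies to $f^{-1}$, and we invert the
resulting decomposition.
\end{proof}

\end{document}
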